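\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\NN{\mathbb N}
\def\HH{\mathcal H}
\def\intr{\operatorname{int}}
\def\SL{\operatorname{SL}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{The smallest branch sets of quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
If a quasiregular map in $\RR^n$ has branch points, then the image of the branch set has positive $(n-2)$-dimensional measure [Martio, Rickman and V\"ais\"al\"a 1971], and for $n=3$ so does the branch set itself [Martio and Rickman 1973]. We show that the second statement is also true for $n=4$, while for $n\geq5$ the sharp lower bound for the Hausdorff dimension of the branch set is $n-4$. A branch set of $(n-2)$-dimensional measure zero can only arise from an action of a group $\SL_2(q)$, and it forces the local index to be at least $120$.
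\end{abstract}
\maketitle

\section{Introduction and main results}

In dimension $n\geq3$ a nonconstant quasiregular self-map of $\RR^n$ can fail to be injective only by branching. This was discovered by Zorich~\cite{Zor}, who also constructed a quasiregular analogue of the exponential function. In his study of the dynamics of Zorich maps, Bergweiler~\cite[Remarks 2 and 6]{Ber} singled out the branch set as an obstacle to carrying over further results about entire functions, and he stated that it has Hausdorff dimension at least $n-2$. The classical theorems give this bound for the image of the branch set, but for the branch set itself only when $n=3$. In this paper we find the correct bound in every dimension.

We begin with the definitions and the known results; our general reference is~\cite{Ric}. A continuous map $f$ from a domain in $\RR^n$ to $\RR^n$ is \emph{quasiregular} if $f\in W^{1,n}_{loc}$ and $|Df|^n\leq KJ_f$ almost everywhere for some $K$. We write $K_I(f)$ for its inner dilatation. By Reshetnyak's theorem a nonconstant quasiregular map is a \emph{branched covering}, that is, it is continuous, open and discrete. The \emph{branch set} $B_f$ consists of the points where $f$ is not a local homeomorphism. We denote $s$-dimensional Hausdorff measure by $\HH^s$ and Hausdorff dimension by $\dim$. Throughout, $n\geq3$. Zorich's result reads as follows.

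\begin{theorema}
A quasiregular map $f:\RR^n\to\RR^n$ with $B_f=\emptyset$ is a homeomorphism.
\end{theorema}

The next result is due to Martio, Rickman and V\"ais\"al\"a~\cite{MRV}.

\begin{theoremb}
If $f$ is a branched covering and $B_f\neq\emptyset$, then $\HH^{n-2}(f(B_f))>0$.
\end{theoremb}

Martio and Rickman~\cite{MR} obtained the corresponding statement for $B_f$ in dimension three.

\begin{theoremc}
If $f$ is a branched covering in $\RR^3$ and $B_f\neq\emptyset$, then $\HH^1(B_f)>0$.
\end{theoremc}

For quasiregular maps with $n\geq4$, Theorem~B and local H\"older continuity give $\dim B_f\geq(n-2)(2/K_I(f))^{1/(n-1)}$. This bound tends to zero as the dilatation grows, and we know of no earlier bound that is independent of the dilatation. In the other direction, $\dim B_f<n$; see~\cite{BH}.

There is one well-known branched covering with a small branch set. Let $G\subset\operatorname{SO}(4)$ be the binary icosahedral group, which has order $120$ and is isomorphic to $\SL_2(5)$. By the double suspension theorem of Cannon and Edwards~\cite{Can,Edw}, the space $(\RR^4/G)\times\RR^{n-4}$ is homeomorphic to $\RR^n$ for $n\geq5$. The orbit map thus becomes a branched covering of $\RR^n$ whose branch set is a plane of codimension four. Heinonen~\cite[\S7]{Hei} recorded, for $n=5$, the question whether a quasiregular map can branch in this way.

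Put
\[
d(n):=n-2\quad\text{for } n=3,4,\qquad d(n):=n-4\quad\text{for } n\geq5.
\]

\begin{theorem}\label{thm1}
If $f$ is a branched covering in $\RR^n$ and $B_f\neq\emptyset$, then $\HH^{d(n)}(B_f)>0$. The Hausdorff dimensions of the nonempty branch sets of nonconstant quasiregular maps in $\RR^n$ are precisely the numbers in the interval $[d(n),n)$.
\end{theorem}

The lower bound comes from a description of all branched coverings for which the analogue of Theorem~C fails.

\begin{theorem}\label{thm2}
Let $f$ be a branched covering in $\RR^n$ with $B_f\neq\emptyset$ and $\HH^{n-2}(B_f)=0$. Then $n\geq5$, and every point of a dense open subset of $B_f$ has a neighborhood $U$ with the following properties.
\begin{itemize}
\item[(a)] The fibers of $f|U$ are the orbits of an action of $\SL_2(q)$, for a prime $q\geq5$. The action fixes $B_f\cap U$ pointwise and is free elsewhere.
\item[(b)] $B_f\cap U$ is a $\ZZ/2$-cohomology manifold of dimension $n-4$.
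\end{itemize}
In particular, the local index of $f$ is at least $120$ at every branch point.
\end{theorem}

The exceptional case does occur among quasiregular maps.

\begin{theorem}\label{thm3}
For every $n\geq5$ there is a quasiregular map $f:\RR^4\times\RR^{n-4}\to\RR^n$ whose fibers are the orbits of $G$. Its branch set is $\{0\}\times\RR^{n-4}$.
\end{theorem}

Section~\ref{prelims} collects the tools. Theorem~\ref{thm2} is proved in section~\ref{lower}, which does not depend on the later sections. Sections~\ref{block} and~\ref{tubes} contain the topological construction behind Theorem~\ref{thm3}, and the proof of that theorem is completed in section~\ref{proof3}. Theorem~\ref{thm1} is deduced in section~\ref{examples}.

Theorem~\ref{thm2} rests on Smith theory and on the classification of groups with periodic cohomology. Such groups were recently used by Zhong~\cite{Zho} for a different problem on branch sets, and the special role of $G$ among linear groups is known from Lange's work~\cite{Lan}. For Theorem~\ref{thm3} we use the finiteness method of Tukia and V\"ais\"al\"a~\cite{TV}, finger moves in the manner of Casson, and Nash--Kuiper corrugations. The way in which perfectness of $G$ enters section~\ref{block} was suggested by homology surgery; compare~\cite{Hau}.

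We add some remarks.

\begin{remark}
Theorems~A and~\ref{thm1} show that a nonconstant quasiregular map $f:\RR^n\to\RR^n$ with $\HH^{d(n)}(B_f)=0$ is a homeomorphism. The exponent $d(n)$ cannot be increased.
\end{remark}

\begin{remark}
In every dimension, a nonempty branch set has positive $\HH^{n-2}$-measure if $f$ is less than $120$-to-one. The same holds if $f$ is quasiregular with $K_I(f)\leq120$. Indeed, otherwise the local index is at least $K_I(f)$ on $B_f$, so $f$ satisfies a pointwise Lipschitz condition there~\cite[III.4.7]{Ric}. Then $\HH^{n-2}(f(B_f))=0$, contrary to Theorem~B.
\end{remark}

\begin{remark}
The map in Theorem~\ref{thm3} extends to a quasiregular self-map of $S^n$ branched along a round $(n-4)$-sphere. This answers the question in~\cite{Hei}. By a theorem of Martin~\cite{Mar}, there is also a uniformly quasiregular map with this branch set.
\end{remark}

\begin{remark}
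If $B_f\cap U$ in Theorem~\ref{thm2} is a topological manifold, as it must be for $n\leq6$, then $q=5$. This follows from Lemma~\ref{smith}, since the mod $q$ cohomology of $\SL_2(q)$ has period $q-1$. We do not know whether other primes can occur for larger $n$.
\end{remark}

\section{Preliminaries}\label{prelims}

Let $f$ be a branched covering, which we may assume to be sense-preserving. We use the following facts from~\cite[I.4]{Ric}. The local index $i(x,f)$ is upper semicontinuous, and $i(x,f)\geq2$ exactly on $B_f$. Given $x_0$, let $V_r$ be the ball of radius $r$ about $f(x_0)$, and let $U_r$ be the component of $f^{-1}(V_r)$ containing $x_0$. The sets $U_r$ form a neighborhood basis at $x_0$. For small $r$ the map $f:U_r\to V_r$ is proper, $U_r\cap f^{-1}(V_s)=U_s$ for $s<r$, and
\begin{equation}\label{degree}
\sum_{x\in U_r\cap f^{-1}(y)}i(x,f)=i(x_0,f)\quad\text{for } y\in V_r.
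\end{equation}
The set $B_f$ separates no domain. We also use Szpilrajn's theorem that a set with $\HH^{k}$-measure zero has topological dimension less than $k$. The following lemma is well known; see~\cite{MRV}.

\begin{lemma}\label{simply}
If $A$ is closed in a ball $O\subset\RR^n$ and $\HH^{n-2}(A)=0$, then every loop in $O\setminus A$ is null-homotopic in $O\setminus A$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a closed polygon in $O\setminus A$. The lines joining $\gamma$ to $A$ cover a locally Lipschitz image of $A\times\gamma\times\RR$, which is a null set. The cone over $\gamma$ from a point of $O$ outside this set misses $A$.
\end{proof}

The rest of this section is needed only for Theorem~\ref{thm3}. Let $P=S^3/G$ be the Poincar\'e sphere. We have $H_1(G)=H_2(G)=0$ and $\pi_2(P)=0$. By Freedman's theorems, $P$ bounds a compact contractible topological $4$-manifold $W$ whose double is $S^4$. Let $W^+$ be $W$ with an outer collar attached, and regard $W\subset W^+\subset\RR^4$. We call $W\times\{t\}$ a \emph{slice} and $W\times[a,b]$ a \emph{block}, and likewise for $W^+$. Every block is a $5$-ball. Its boundary consists of two \emph{ends} and the \emph{lateral boundary} $P\times[a,b]$.

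We work with topological manifolds and locally flat submanifolds. Transversality, general position, isotopy extension and handle decompositions are available in dimension five~\cite{FQ,KS}. We use them in the following forms.

(T1) Let $Q$ be a compact $5$-manifold and $\partial_0Q$ a codimension zero part of its boundary with $(Q,\partial_0Q)$ $1$-connected. Then $Q$ is built on $\partial_0Q$ from handles of index at least $2$. The cocores, which have dimension at most $3$, form together with the remaining boundary a \emph{spine}. The complement of a thin neighborhood of the spine is a collar on $\partial_0Q$.

(T2) A generic homotopy of a compact surface in a $5$-manifold is an isotopy apart from finitely many crossing changes. Up to isotopy, a crossing change is a \emph{finger move}: one sheet is tubed along an arc to a meridian $2$-sphere of another. The result depends only on a sign and on the homotopy class of the arc. Two moves of opposite sign along homotopic arcs cancel, by an isotopy supported near a disc spanned by the arcs. If the surface consists of proper discs whose boundaries are free to move, crossing changes can be pushed off the boundary.

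(T3) For every $\varepsilon>0$ there is a homeomorphism of $W^+\times\RR$ that commutes with $t\mapsto t+1$, is the identity near the boundary, changes $t$ by less than $\varepsilon$, and takes each slice $W\times\{t\}$ to a set of diameter less than $\varepsilon$. This is the double suspension theorem in the form given by the cell-like approximation theorem and Bing's shrinking criterion; see~\cite{Dav}.

Finally, consider a link of $2$-spheres with trivial normal bundles in the interior of $E=P\times[0,1]^2$. Each component is null-homotopic, so it gives an immersed $3$-sphere in the trace of the surgery on the link. These spheres have intersection numbers $\lambda(x,y)\in\ZZ[G]$, which form a skew-hermitian form and do not depend on the null-homotopies. They also have self-intersection numbers $\mu(x)$, which we take in $\ZZ[G]$ modulo $1$ and the elements $g+g^{-1}$; see~\cite[Chapter 5]{Wal}. A finger move from $x$ to $y$ along an arc representing $g$ changes $\lambda(x,y)$ by $\pm g$, or $\mu(x)$ if $x=y$. It affects no other pair.

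\begin{lemma}\label{surgery}
Suppose that after an elementary change of basis over $\ZZ[G]$, $\mu$ vanishes on the basis and $\lambda$ is given by an integer matrix of determinant $\pm1$. Then surgery on the link yields a manifold homeomorphic to $E$ relative to the boundary.
\end{lemma}

\begin{proof}
We may take the link and the trace to be smooth. A unimodular skew-symmetric form over $\ZZ$ has a symplectic basis, and $\mu$ vanishes on it. By the Whitney trick~\cite[Theorem 5.2]{Wal} this basis is represented by disjoint pairs of embedded $3$-spheres, the two spheres in a pair meeting once. Their normal bundles are trivial. So the trace is the connected sum of copies of $S^3\times S^3$ with a cobordism whose relative homology over $\ZZ[G]$ vanishes. The torsion of this cobordism is that of the change of basis, which is zero. Both of its ends have fundamental group $G$, so the $s$-cobordism theorem applies.
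\end{proof}

\section{The lower bound for the branch set}\label{lower}

In this section we prove Theorem~\ref{thm2}. As the local index is an upper semicontinuous function with values in $\NN$, the points of $B_f$ near which it is constant on $B_f$ form a dense open subset of $B_f$. Let $x_0$ be such a point and put $m:=i(x_0,f)\geq2$.

Take $R$ so small that~\eqref{degree} holds for $r\leq R$ and the index equals $m$ on $F:=B_f\cap U_R$. By~\eqref{degree}, every point of $F$ is the only preimage in $U_R$ of its image. Hence $f$ maps $F$ homeomorphically onto a closed subset $F'$ of $V_R$, and
\begin{equation}\label{cover}
f:U_r\setminus F\to V_r\setminus F'
\end{equation}
is a connected $m$-sheeted covering for all $r\leq R$.

\begin{lemma}
The covering~\eqref{cover} is regular for small $r$.
\end{lemma}

\begin{proof}
Choose a ball $O$ and $r$ with $U_r\subset O\subset U_R$. Suppose that a loop $\gamma$ in $V_r\setminus F'$ has one closed lift. By Lemma~\ref{simply} this lift is null-homotopic in $O\setminus F$. Thus $\gamma$ is null-homotopic in $V_R\setminus F'$, and all its lifts are closed.
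\end{proof}

Fix such an $r$ and let $\Gamma$ be the group of deck transformations, so that $|\Gamma|=m$. Since $f$ is proper and the points of $F'$ have single preimages, each deck transformation extends continuously by the identity on $F$. Thus $\Gamma$ acts on $U_r$, its orbits are the fibers of $f$, and every nontrivial subgroup has fixed point set $F\cap U_r$.

\begin{lemma}\label{smith}
The group $\Gamma$ is perfect. For each prime $p$ dividing $m$ there is an integer $k_p\geq3$ such that
\begin{itemize}
\item[(i)] near $x_0$, the set $F$ is a $\ZZ/p$-cohomology manifold of dimension $n-k_p$;
\item[(ii)] $H^j(\Gamma;\ZZ/p)=0$ for $0<j<k_p-1$;
\item[(iii)] $H^j(A;\ZZ/p)\cong H^{j+k_p}(A;\ZZ/p)$ for every subgroup $A$ of $\Gamma$ and all large $j$.
\end{itemize}
\end{lemma}

\begin{proof}
We use coefficients in $\ZZ/p$. By Smith's theorem, the fixed point set of a group of order $p$ acting on a manifold is locally a $\ZZ/p$-cohomology manifold; see~\cite[Chapter V]{Bor} or~\cite[V.16]{Bre}. This gives (i) for some $k=k_p$. The topological dimension of $F$ is at most $n-3$, so $k\geq3$.

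By duality in the manifold $U_s$, the group $H^j(U_s,U_s\setminus F)$ is the Borel--Moore homology of $F\cap U_s$ in degree $n-j$. As $s\to0$, the direct limit of these groups is the local homology of $F$ at $x_0$. The same argument applies to $F'$ in the manifold $V_s$, and $F'$ is homeomorphic to $F$. Hence both
\[
\varinjlim H^*(U_s\setminus F)\quad\text{and}\quad\varinjlim H^*(V_s\setminus F')
\]
are isomorphic to the cohomology of $S^{k-1}$.

For a subgroup $A$, the direct limit of the spectral sequences of the coverings is a spectral sequence
\[
H^i\bigl(A;\varinjlim H^j(U_s\setminus F)\bigr)\Longrightarrow\varinjlim H^{i+j}\bigl((U_s\setminus F)/A\bigr).
\]
Its only nonzero rows are $j=0$ and $j=k-1$. For $A=\Gamma$ the abutment vanishes in degrees strictly between $0$ and $k-1$, which gives (ii). In particular $H^1(\Gamma;\ZZ/p)=0$ for all $p$ dividing $m$, so $\Gamma$ is perfect. It therefore acts trivially on the one-dimensional coefficient module in the row $j=k-1$. For any $A$ the abutment vanishes in degrees above $n$. So the differential between the two rows is an isomorphism in large degrees, and this is (iii).
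\end{proof}

The space $H^j(\ZZ/p\times\ZZ/p;\ZZ/p)$ has dimension $j+1$. Thus (iii) implies that every abelian subgroup of $\Gamma$ is cyclic. By Suzuki's theorem~\cite{Suz}, a nonsolvable group with this property has a subgroup of index at most two of the form $\SL_2(q)\times Z$, with $q\geq5$ prime and $Z$ solvable; see also~\cite[IV.6]{AM}. As $\Gamma$ is perfect and nontrivial, $\Gamma\cong\SL_2(q)$. This proves (a), and $m=q(q^2-1)\geq120$. By upper semicontinuity, the index is at least $120$ on all of $B_f$.

The group $H^j(\SL_2(q);\ZZ/2)$ is nonzero exactly when $j\equiv0$ or $3$ modulo $4$; see~\cite{AM}. By (ii) we have $k_2\leq4$, and by (iii) $k_2$ is a multiple of $4$. Hence $k_2=4$. This proves (b), after decreasing $r$, and shows that $n\geq4$.

If $n=4$, then $x_0$ is isolated in $F$. For small $r$ the base of~\eqref{cover} is then a punctured ball, which has no connected covering of degree $m\geq2$. So $n\geq5$, and Theorem~\ref{thm2} is proved.

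\section{Stretching a block}\label{block}

The image of the branch set in Theorem~\ref{thm3} will be the intersection of nested copies of $W\times\RR^{n-4}$. For quasiregularity these copies must consist of small blocks of controlled shape. The theorem behind (T3) makes the blocks small, but gives no control of their shape. We shall instead stretch the ambient space by a large factor while keeping the shapes in a finite list. This section treats a single block.

Let $Q=W^+\times[0,1]$ and $N=W\times[0,1]$. Let $D\subset Q$ be a connected, properly embedded, compact $4$-manifold dividing $Q$ into $Q_-$ and $Q_+$. Let $C=D\times[-1,1]$ be a bicollar and $R_\pm$ the closure of $Q_\pm\setminus C$. Let $\Delta\subset Q$ be a compact surface, meeting $\partial Q$ in part of its boundary, and let $\Sigma$ be the frontier of a regular neighborhood of $\Delta$. We assume that this neighborhood, the set $C$ and the ends of $Q$ are pairwise disjoint. Either of $D$ and $\Delta$ may be empty.

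For an even integer $\ell>0$, let $Q_\ell$ be obtained by cutting $Q$ along $D\cup\Sigma$ and inserting the \emph{neck} $(D\cup\Sigma)\times[0,\ell]$. A bicollar of $D\cup\Sigma$ gives a homeomorphism $Q\to Q_\ell$, the \emph{standard stretch}.

\begin{proposition}\label{stretch}
If $D\neq\emptyset$, suppose that the pairs $(Q_\pm,D)$ are $1$-connected and that no slice of $N$ meets both $R_-$ and $R_+$. Then for every $\ell$ there are a homeomorphism $\Phi:Q\to Q_\ell$, equal to the standard stretch on $\partial Q$, and a subdivision of $N$ into blocks, each suitably parametrized by $W\times[0,1]$, with the following property. Up to integer translations along the neck, the restrictions of $\Phi$ to these blocks belong to a finite set that is independent of $\ell$.
\end{proposition}

We say that $N$ crosses a hypersurface \emph{in slices} if the intersection consists of finitely many slices, near which $\pm t$ is a collar coordinate of the hypersurface. Stretching along such a hypersurface merely inserts products $W\times[0,\ell]$ into $N$, and these can be cut into translates of one block. We may move $N$ by any isotopy of $Q$ that fixes $\partial Q$ and does not depend on $\ell$. We first show how this takes care of $\Sigma$.

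\begin{lemma}\label{bits}
A block whose ends miss the regular neighborhood of $\Delta$ can be isotoped, relative to its ends, so that it crosses $\Sigma$ in slices.
\end{lemma}

\begin{proof}
Take a slightly thicker block. Shrink it towards a spine as in (T1), with $\partial_0$ the lateral boundary. By general position it then meets $\Delta$ in finitely many proper discs. The block is contractible, so these discs are homotopic, with their boundaries moving in the lateral boundary, to discs lying in the interiors of disjoint sub-blocks. By (T2) they are isotopic to such discs. After changing the parametrization of the block by an isotopy, we may assume that they lie in disjoint sub-blocks themselves.

Each sub-block is a $5$-ball, in which a proper $2$-disc is unknotted. Hence the union of these sub-blocks with a thin neighborhood of $\Delta$ is again a regular neighborhood of $\Delta$. The thinner block crosses its frontier in slices. Now move this neighborhood to the given one by an isotopy.
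\end{proof}

If $D=\emptyset$, this proves the proposition. If $N$ misses $R_+$ or $R_-$, we first push it off $D$ along the collar. In the remaining case we cut $N$ along slices $W_1,\dots,W_s$, where $s\geq1$, into blocks that alternately miss $R_+$ and $R_-$. The slices $W_j$ miss both sets. Put $\pi:=\pi_1(D)$.

\begin{lemma}\label{group}
After an isotopy of $N$ that preserves these properties, the kernel of the surjection $\pi_1(C\setminus N)\to\pi$ is a group $G_1$ that maps isomorphically onto $\pi_1(Q\setminus N)=G$. It is the image of $\pi_1(\partial W_j)$ for each $j$.
\end{lemma}

\begin{proof}
Let $Y_\pm$ be a spine of $R_\pm$ as in (T1), with $\partial_0R_\pm=D\times\{\pm1\}$, and put $Y=Y_-\cup Y_+$. We shall move $Y$ and $N$, and at the end replace $R_\pm$ by a thin neighborhood of $Y_\pm$. This is equivalent to moving $N$ alone.

Give each of the blocks a handle decomposition on its lateral boundary as in (T1). By reparametrizing $t$, arrange that the cores of the $2$-handles lie in a short sub-block that is adjacent to one of the $W_j$ and misses $Y$. Put the spines of the blocks in general position with $Y$, and shrink the blocks to thin neighborhoods of their spines. Let
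\[
\Gamma:=\pi_1\bigl(Q\setminus(N\cup Y)\bigr),
\]
and let $G_j\subset\Gamma$ be the image of $\pi_1(\partial W_j)$, for fixed base paths. By general position $\Gamma$ maps onto both $G$ and $\pi_1(Q\setminus Y)=\pi$. Each $G_j$ maps isomorphically onto $G$ and trivially to $\pi$.

A singular disc in $Q\setminus Y$ can be pushed off the short blocks around the $W_j$, as these are balls missing $Y$. It can then be made transverse to the spines. So the kernel of $\Gamma\to\pi$ is normally generated by meridians of $3$-dimensional cocores in $N$. The set $Y$ meets such a cocore in dimension at most one and does not separate it. Hence each meridian is conjugate to the boundary of the corresponding core, and thus to an element of some $G_j$. The kernel of $\Gamma\to\pi$ is therefore the normal closure of the $G_j$.

The kernel of $\Gamma\to G$ is normally generated by meridians of $Y$. Since $\Gamma$ is finitely generated, it is generated by $G_1$ and finitely many based meridians $y_1,\dots,y_r$ of $Y$. We now make each $y_i$ commute with each $G_j$.

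Suppose that $y_i$ is a meridian of $Y_+$, and let $g\in G_j$. On one side of $W_j$ lies a block that is allowed to meet $R_+$. In a short sub-block on this side, choose a proper disc bounded by a curve representing $g$, and extend it slightly beyond $N$. Thicken the disc to a $4$-ball. Replace $Y_+$ by its connected sum with the boundary of this ball, along an arc determined by the base paths. This is an isotopy of $Y_+$. Outside $N$ the added $3$-sphere is a boundary-parallel solid torus whose core represents $g$. By van Kampen's theorem, removing this solid torus adds to $\Gamma$ one generator commuting with $g$, and the connected sum identifies this generator with $y_i^{\pm1}$. So the move adds the relation $[g,y_i]=1$. Meridians of $Y_-$ are treated on the other side of $W_j$.

After finitely many moves, $\Gamma$ is replaced by a quotient in which $M=\langle y_1,\dots,y_r\rangle$ commutes with every $G_j$. Then $\Gamma=G_1M$, and $G_1$ is normal. If $g=g_1y\in G_j$ with $g_1\in G_1$ and $y\in M$, then $y$ is central in $M$. So $G_j$ has abelian image in $\Gamma/G_1$. As $G_j$ is perfect, $G_j=G_1$. The kernel of $\Gamma\to\pi$ is thus $G_1$.
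\end{proof}

\begin{lemma}\label{hyper}
There is a hypersurface $D'\subset C$ with $\partial D'=\partial D$ that separates $R_-$ from $R_+$, that $N$ crosses in the slices $W_j$, and for which $Z:=D'\setminus\bigcup_j\intr W_j$ satisfies $\pi_1(Z)\cong\pi_1(C\setminus N)$.
\end{lemma}

\begin{proof}
Choose a function on $Q$ that is negative on $R_-$ and on the blocks missing $R_+$, and positive on $R_+$ and on the other blocks, except that it equals $\pm(t-t_j)$ near each slice $W_j=W\times\{t_j\}$. Let it be the collar coordinate near $\partial D\times[-1,1]$. Transversality gives a level set $D'$ with all the required properties but the last.

Now $Z$ cuts $C\setminus\intr N$ into two parts. Decompose one part into handles on $Z$, and transfer the handles of index at most $2$ to the other part. Then do the same for the other part. A transferred handle reappears as a dual handle of index at least $3$. So in the end both parts are built on the new $Z$ from handles of index at least $3$.
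\end{proof}

Let $Q'_\pm$ and $C_\pm$ be the parts into which $D'$ cuts $Q$ and $C$. Apply Lemma~\ref{bits} to the blocks in $Q'_\pm$, so that $N$ also crosses $\Sigma$ in slices. This does not change $Z$. All further changes take place away from $\Sigma$, and we ignore $\Sigma$ from now on.

Let $T$ be the cobordism from $D'$ to $D'$ obtained from $C_+$ and $C_-$ by gluing $D\times\{1\}$ to $D\times\{-1\}$. With $\nu=\ell/2$, the long collar $D\times[-1,\ell+1]$ in $Q_\ell$ consists of $\nu+1$ copies of $C$. Cutting each of them along $D'$, we find
\begin{equation}\label{stack}
Q_\ell=Q'_-\cup\underbrace{T\cup\dots\cup T}_{\nu}\cup\,Q'_+ .
\end{equation}

\begin{lemma}\label{link}
Relative to its boundary, $T$ is obtained from $D'\times[0,1]$ by surgery on a link of $2$-spheres in $Z\times(0,1)$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{group} and~\ref{hyper}, inclusion gives $\pi_1(D')=\pi_1(Z)/G_1\cong\pi_1(C)$. Van Kampen's theorem then gives $\pi_1(C_\pm)\cong\pi$ as well. So $C_\pm$ is built on $D'$ from handles of index $2$ and $3$, and the $2$-handles are attached along null-homotopic circles.

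The double of $C_\pm$ along $D\times\{\pm1\}$ is therefore obtained from $D'\times[0,1]$ by surgery on null-homotopic circles and then on $2$-spheres. The first surgeries produce the double of a submanifold of $Q$, which is spin. Hence they amount to connected sums with $S^2\times S^3$, and can be replaced by surgeries on unknotted $2$-spheres. By general position all the $2$-spheres can be taken to form one link in $D'\times(0,1)$. The union of the two doubles is $C_+\cup\overline{C}_+\cup\overline{C}_-\cup C_-$, where bars denote reversed cobordisms. The two middle terms form the product $\overline C$, so this union is $T$.

It remains to move the link into $Z\times(0,1)$. The preimage $\widehat Z$ of $Z$ in the universal cover of $D'$ has fundamental group $G_1$. Since $H_2(W,\partial W)=0$, the group $H_2(\widehat Z)$ maps onto $\pi_2(D')$. Since $H_2(G)=0$, the group $\pi_2(\widehat Z)$ maps onto $H_2(\widehat Z)$. So the link is homotopic to a link in $Z\times(0,1)$. By (T2) it is isotopic to one obtained from the latter by finger moves. The arcs for these moves can be taken in $Z\times(0,1)$, because $\pi_1(Z)$ maps onto $\pi_1(D')$.
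\end{proof}

\begin{proof}[Proof of Proposition~\ref{stretch}]
Let $Q^\nu=Q'_-\cup(D'\times[0,\nu])\cup Q'_+$, and let $N^\nu\subset Q^\nu$ be obtained from $N$ by inserting the products $W_j\times[0,\nu]$. The pair $(Q^\nu,N^\nu)$ is homeomorphic to $(Q,N)$. In particular, the closure of $Q^\nu\setminus N^\nu$ is $E=P\times[0,1]^2$.

Let $x_i$ be the copy in $Z\times(i-1,i)$ of the link in Lemma~\ref{link}, regarded as a column of $r$ spheres. By~\eqref{stack}, surgery on $x_1,\dots,x_\nu$ turns $Q^\nu$ into $Q_\ell$. This surgery leaves $N^\nu$ intact, but it may change $E$. We shall isotope the link in $Q^\nu$, letting it pass through $N^\nu$, until the surgery no longer changes $E$.

Let $I\subset\ZZ[G]$ be the augmentation ideal. Consider two finger moves of opposite sign along arcs in $Z\times[0,\nu]$ that differ by a loop in $G_1$. The arcs are homotopic in $D'\times[0,\nu]$, so by (T2) the two moves together are realized by an isotopy supported near a disc. Since $G_1$ maps onto $G$, such \emph{double moves} allow us to change any one of the numbers $\lambda$ or $\mu$ by any element of $I$.

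Choose the null-homotopies of the $x_i$ by sliding along $[0,\nu]$ and then using one fixed null-homotopy. Then $\lambda(x_i,x_i)$ and $\mu(x_i)$ do not depend on $i$ or $\nu$. By double moves in each $Z\times(i-1,i)$ we make $\lambda(x_i,x_i)$ an integer matrix and $\mu(x_i)=0$. Sliding also shows that the matrix $\lambda(x_i,x_j)$ is the same for all $i<j$ and all $\nu$. Write it as $\Theta+\Theta'$, where $\Theta$ has integer entries and $\Theta'$ has entries in $I$. The spheres $x_i$ and $x_j$ may be far apart, but we have to remove $\Theta'$ by moves of bounded length.

Since $G$ is perfect, $I=I^2$. Let $\xi$ be a column of generators of $I$ as a left ideal. Then $\xi=M_0\xi$ for some matrix $M_0$ over $I$, and each element of $I$ has the form $\alpha\xi$ with a row $\alpha$ over $I$. Forming block diagonal matrices from $r$ copies of $\xi$ and of $M_0$, we obtain matrices $\Xi$, $M$ and $A$ over $I$ with
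\begin{equation}\label{nakayama}
\Theta'=A\Xi\quad\text{and}\quad M\Xi=\Xi.
\end{equation}

In small balls in each $Z\times(i-1,i)$ add Hopf links of $2$-spheres, forming columns $u_i$ and $v_i$ with $\lambda(u_i,v_i)=1$, the identity matrix of the size of $M$. Surgery on a Hopf link in a ball gives a ball again, so the result of the surgery is still $Q_\ell$. By double moves arrange that
\[
\lambda(u_i,x_i)=\Xi,\qquad\lambda(u_i,v_{i+1})=-M,\qquad\lambda(x_i,v_{i+1})=A.
\]
All other numbers involving the new spheres remain zero, apart from those given by skew symmetry. Put
\[
\tilde u_i:=\sum_{k=i}^{\nu}M^{k-i}u_k,\qquad x_i':=x_i-A\tilde u_{i+1},
\]
where $\tilde u_{\nu+1}=0$. Then $\lambda(\tilde u_i,v_j)=\delta_{ij}$ and $\lambda(x'_i,v_j)=0$. By~\eqref{nakayama}, $\lambda(\tilde u_i,x_j)$ equals $\Xi$ for $j\geq i$, and it is zero for $j<i$. It follows that
\[
\lambda(x_i',x_j')=\Theta+\Theta'-A\Xi=\Theta\quad\text{for } i<j,
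\]
while $\lambda(x'_i,x_i')=\lambda(x_i,x_i)$ and $\mu(x_i')=0$. Adding combinations of the $v_j$ to the $x_i'$, we make them orthogonal to the $\tilde u_j$ without changing these values.

In the new basis $\mu$ vanishes and $\lambda$ is an integer matrix. It therefore equals its image under the augmentation, which is a linking matrix of the link in the ball $Q^\nu$. This matrix is unimodular, because the surgery produces the ball $Q_\ell$. By Lemma~\ref{surgery}, surgery on the modified link does not change $E$ relative to its boundary. We thus obtain a homeomorphism $\Phi:Q\to Q_\ell$ that is standard on $\partial Q$ and takes $N$ onto the surviving copy of $N^\nu$.

Finally, we use the same double moves for every $i$ and $\nu$, omitting those that would involve the index $\nu+1$. By general position, the discs for these moves and all their translates can be taken disjoint. So the modified link is the image of the original one under a product of translates of finitely many homeomorphisms with disjoint compact supports. We also use the same identification with $T$ for each surgered piece $D'\times[i-1,i]$. Hence the blocks $W_j\times[i-1,i]$ of $N^\nu$ are embedded in $Q_\ell$ in only finitely many ways, up to translation along the neck. The remaining blocks do not depend on $\ell$.
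\end{proof}

\section{Construction of thin tubes}\label{tubes}

A \emph{tube} is a locally flat embedding $e:W^+\times\RR\to\RR^5$ with $e(x,t+m)=e(x,t)+(0,0,0,0,a)$ for some $m,a\in\NN$. The \emph{type} of $e$ at $j\in\ZZ$ is the map $(x,t)\mapsto e(x,t+j)$ on $W^+\times[-1,1]$, taken modulo translations in $\ZZ^5$. A family of tubes has \emph{finite type} if only finitely many types occur in it. Its \emph{$i$-th width} $\eta_i$ is the largest oscillation of the $i$-th coordinate on a type.

In the constructions below, every choice made on a block depends only on the types at nearby integers. Such choices preserve both periodicity and finite type.

For $1\leq k\leq5$ and even $\ell$, let $c:\RR^5\to\RR^5$ act on the $k$-th coordinate by collapsing each interval $[j(\ell+1),j(\ell+1)+\ell]$ to $j$ and translating the intervals in between. Thus the domain of $c$ is its range stretched along $H:=\{x_k\in\ZZ\}$.

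\begin{lemma}\label{direction}
There is an absolute constant $C_0$ with the following property. Let $\mathcal E$ be a family of finite type with $\eta_k<1/C_0$. For every $e\in\mathcal E$ and every even $\ell$ there are a tube $e'$, a homeomorphism $\Phi$ of $\RR^5$ and an increasing homeomorphism $\vartheta$ of $\RR$, all compatible with the periods, such that
\begin{itemize}
\item[(i)] $e'(x,t)=\Phi(e(x,\vartheta(t)))$ for $x\in W$;
\item[(ii)] $c\circ\Phi$ changes the $i$-th coordinate by at most $C_0\eta_i$, for each $i$;
\item[(iii)] the family of all the $e'$ has finite type, and its $i$-th width is at most $C_0\eta_i$ for $i\neq k$.
\end{itemize}
\end{lemma}

\begin{proof}
We modify the tubes until Proposition~\ref{stretch} applies to each block $Q=e(W^+\times[j,j+1])$. On $W\times\RR$ each modification is induced by a homeomorphism of $\RR^5$ that changes the $i$-th coordinate by at most a fixed multiple of $\eta_i$. Parts (i) and (ii) and the estimate of the widths will follow from this.

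\emph{Step 1.} The integer slices can be made to miss any given closed, nowhere dense, $\ZZ^5$-periodic set. To do this, thin the tube slightly near $t=j$, keeping $W\times\RR$ fixed. A short block of the thinned tube is a ball in the interior of the old one, and we shrink it into a small open set by an isotopy supported near $t=j$. We apply this to $H$, and then make the lateral boundaries transverse to $H$.

Each block $Q$ meets at most one hyperplane of $H$. If it meets one, let $D=Q\cap H$ and let $Q_\pm$ be the parts on the two sides. These sets may be disconnected.

\emph{Step 2.} For each of the finitely many blocks $Q$ modulo $\ZZ^5$, choose finitely many smooth arcs in $Q_\pm$, away from the ends and with endpoints in $D$, such that every path in $Q_\pm$ with endpoints in $D$ can be homotoped into the union of $D$ and these arcs. Each arc bounds, together with an arc in $H$, a smooth disc $\tau$ on the same side of $H$ and close to the convex hull of $Q$. By general position in the torus $\RR^5/\ZZ^5$, all these discs and their integer translates can be taken embedded and disjoint.

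Repeat Step~1, away from $H$ and from the arcs of the given block, so that the integer slices also miss the discs. Make the lateral boundaries transverse to the discs. Pushing $H$ across thin neighborhoods of all the discs gives a hypersurface $\chi(H)$, where $\chi$ is a $\ZZ^5$-periodic homeomorphism supported near the discs.

The discs meet a block $Q$ in a compact surface. Let $S$ be the union of its components that meet $H$, and let $\Delta$ be the union of the others. Then $\chi(H)\cap Q=\widetilde D\cup\Sigma$, where $\Sigma$ is the frontier of a regular neighborhood of $\Delta$, and $\widetilde D$ is obtained from $D$ by transferring a neighborhood of each component of $S$ to the opposite side.

The two sides of $\widetilde D$ are $1$-connected relative to $\widetilde D$. Indeed, a path in a transferred neighborhood can be pushed to its frontier, as $S$ has codimension three. A path in $Q_\pm\setminus S$ with endpoints in $D$ can be homotoped into $D\cup S$, since $S$ contains the chosen arcs. By general position the homotopy can be kept off $S$ and made to end in $\widetilde D$. As $Q$ is connected, it also follows that $\widetilde D$ is connected, or empty if $D$ is. We now replace $e$ by $\chi^{-1}\circ e$ and write $D$ for $\widetilde D$.

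\emph{Step 3.} Fix a thin bicollar of $D$ in each block. Precompose the tubes with one homeomorphism from (T3), with $\varepsilon$ so small that no slice of the inner tube $e(W\times\RR)$ crosses a bicollar from one side to the other.

For small $\varepsilon$ this changes $Q$ only inside two short blocks about its ends that miss $H$. The new end cuts such a short block into two pieces. Both pieces are simply connected by van Kampen's theorem, as the short block and the end are. So the pairs $(Q_\pm,D)$ remain $1$-connected.

\emph{Step 4.} We have $c^{-1}(Q)=Q_\ell$. Apply Proposition~\ref{stretch} to each block, and extend the resulting homeomorphisms by a standard stretch outside the tube. This gives a homeomorphism $\Phi$ for which $c\circ\Phi$ preserves each block and is close to the identity elsewhere. After reparametrizing $t$, the restriction of $\Phi\circ e$ to $W\times\RR$ has only finitely many types as $e$ and $\ell$ vary. We obtain $e'$ by identifying $W^+$ with $W$ along a collar. On $W$ this identification agrees with a homeomorphism of $W^+$ that is the identity near the boundary, so (i) and (ii) are retained.
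\end{proof}

Let $V_5=W\times\RR\subset\RR^5$, and let $\iota:W^+\to\intr W$ be an embedding obtained by shrinking along a collar. In the next statement, \emph{periodic} refers to the translation $(x,t)\mapsto(x,t+1)$.

\begin{proposition}\label{thin}
There are constants $M_0,C_1$ and a periodic subcomplex $Y_5\subset\intr V_5$ of the $4$-skeleton of a cubical grid with the following property. For arbitrarily large $L\in\NN$ there are an integer $m\geq2$ and an embedding $e:V_5\to\intr V_5$, smooth on a neighborhood of $V_5$, such that
\begin{itemize}
\item[(i)] the norms of $D(Le)$, $(D(Le))^{-1}$ and $D^2(Le)$ are at most $M_0$;
\item[(ii)] $e(V_5)$ lies within distance $C_1/L$ of $Y_5$;
\item[(iii)] $e(x,t)=\Psi(\iota x,t/m)$ for a periodic homeomorphism $\Psi$ of $V_5$ that is the identity near $\partial V_5$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose a compact set $W'\subset\intr W$ with $\iota W^+\subset\intr W'$. By the theorem of Edwards and Kirby~\cite{EK}, if $a\in\NN$ is large, then every periodic homeomorphism of $\RR^5$ that moves points by at most $5/a$ agrees on $W'\times\RR$ with a periodic homeomorphism of $V_5$ that is the identity near $\partial V_5$. We also take $a$ so large that the $10/a$-neighborhood of $W'$ lies in $\intr W$. Let $Y_5$ consist of the cells of dimension at most $4$, in the grid of mesh $1/a$, that come within $6/a$ of $W'\times\RR$.

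By a periodic homeomorphism supported in $W'\times\RR$, move $\iota W^+\times\RR$ off the vertices of the grid. Then use (T3) to make its slices small, and rescale $t$. After multiplying by $a$, we obtain a tube $e_0$ at distance at least $\sigma>0$ from $\ZZ^5$ whose widths are at most $\eta$. Here $\sigma$ is fixed and $\eta$ is as small as we please.

Apply Lemma~\ref{direction} for $k=1,\dots,5$ in turn, with the same $\ell$, each time to the family of all the tubes obtained so far. This is possible if $\eta$ is small, as the $k$-th width is $O(\eta)$ until the $k$-th step. We obtain tubes $e_\ell$ that form a family of finite type. Let $\Phi_\ell$ be the composition of the five homeomorphisms.

Follow the $k$-th coordinate of a point $z$. It changes by $O(\eta)$ before the $k$-th step, and by $O(\eta)$ in that step when measured after applying $c$. Afterwards it changes by an amount bounded independently of $\ell$. For large $\ell$, each coordinate of $\Phi_\ell(z)/(\ell+1)-z$ is thus at most $2$ in modulus. If $z$ lies in $e_0$, then some coordinate of $z$ is at distance at least $\sigma/3$ from $\ZZ$. For $\eta$ small compared with $\sigma$, that coordinate of $\Phi_\ell(z)$ lies within a bounded distance of $(\ell+1)\ZZ$.

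With $L=a(\ell+1)$, the map $e_\ell/L$ therefore satisfies (ii). By the choice of $a$ it also satisfies (iii), with $t/m$ replaced by a homeomorphism of $\RR$ having the same periods. This discrepancy can be absorbed into $\Psi$ by linear interpolation in the $t$-direction.

It remains to make the tubes smooth. We use the smoothing theory of Kirby and Siebenmann~\cite[Essays I and IV]{KS}. In dimension five, the only obstruction to isotoping a homeomorphism to a diffeomorphism lies in $H^3(\,\cdot\,;\ZZ/2)$, and the isotopy can be taken relative and arbitrarily small in the majorant sense. We first smooth on the contractible sets $\intr W^+\times(j-\frac13,j+\frac13)$. Then we smooth on $\intr W^+\times(j,j+1)$ relative to neighborhoods of the two ends; this pair has the cohomology of an interval relative to its endpoints. No obstruction arises.

These changes are induced by homeomorphisms supported in the tube, so (ii) and (iii) persist. Making them type by type, we retain finite type, and this gives (i).
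\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{proof3}

Put $d=n-4$ and $V=W\times\RR^d\subset\RR^n$. \emph{Periodic} now refers to translations by $\ZZ^d$. Take $e$, $L$ and $m$ from Proposition~\ref{thin}; the value of $L$ will be fixed later. For $1\leq i\leq d$, let $e_i:V\to\intr V$ act by $e$ on the variables $(x,t_i)$ and divide the other variables $t_j$ by $L$. Let $\Lambda_i$ be the diagonal matrix with entry $m$ in position $i$ and entry $L$ elsewhere. Then
\begin{equation}\label{ei}
e_i(x,t)=\Psi_i(\iota x,\Lambda_i^{-1}t),
\end{equation}
where $\Psi_i$ is a periodic homeomorphism of $V$ that is the identity near $\partial V$. The maps $Le_i$ satisfy the bounds in Proposition~\ref{thin}(i), where we may take $M_0\geq1$. Their images $e_i(V)$ lie within $C_1/L$ of a periodic cubical complex $Y\subset\intr V$ of dimension less than $n$, which does not depend on $L$.

If we simply composed the $e_i$, their distortions would multiply. We prevent this by correcting each composition along $Y$. The \emph{distortion} of a Riemannian metric at a point is the ratio of the greatest to the least length of a Euclidean unit vector. The distortion of a map is that of the metric it pulls back.

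\begin{lemma}\label{nash}
Let $O$ be a periodic neighborhood of $Y$ with closure in $\intr V$. Let $\mathcal G$ be a family of Riemannian metrics on $V$ which, after normalization to determinant one, are uniformly bounded and have uniformly bounded derivatives. Then there are $\delta>0$ and $M$ such that every $g\in\mathcal G$ admits a diffeomorphism $\varphi$ of $V$, supported in $O$, for which $D\varphi$, $D\varphi^{-1}$ and $D^2\varphi$ are bounded by $M$ and $\varphi^*g$ has distortion at most $2$ in the $\delta$-neighborhood $Y_\delta$ of $Y$.
\end{lemma}

\begin{proof}
Using a finite net and a periodic partition of unity, we approximate the normalized metrics closely by smooth metrics that have, up to translation, only finitely many restrictions to neighborhoods of the cells of $Y$. It suffices to achieve distortion close to $1$ along $Y$ for these metrics, by choices that depend only on these restrictions. The existence of $\delta$ and $M$ then follows from finiteness.

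We proceed by induction over the skeleta. Near a vertex we use a diffeomorphism with a suitable derivative. Let $\sigma$ be a cell of positive dimension, and suppose that the current metric $g$ has distortion less than $1+\varepsilon$ near $\partial\sigma$. Choose a smooth function $\psi$ with compact support in the interior of $\sigma$ such that $g|\sigma+\psi^2|dx|^2$ has distortion less than $1+\varepsilon$ on all of $\sigma$.

As $\sigma$ has positive codimension, we can perform one Nash--Kuiper corrugation in each coordinate direction of $\sigma$; see~\cite{Kui} or~\cite[Chapter 21]{EM}. This isotopes $\sigma$, within an arbitrarily small neighborhood of the support of $\psi$, to an embedding whose induced metric is as close as we please to $g|\sigma+\psi^2|dx|^2$. Extend the isotopy to $V$ and pull back the metric. Now $g|\sigma$ has distortion less than $1+\varepsilon$.

Next apply the Gram--Schmidt process to the coordinate vectors normal to $\sigma$. This makes them $g$-orthogonal to $\sigma$ and to each other, with the same length as a tangential coordinate vector. The linear maps involved are triangular with positive diagonal, so they are joined to the identity by a segment. We cut them off near $\partial\sigma$, where they are $O(\varepsilon)$-close to the identity. By uniqueness of tubular neighborhoods they are realized by a diffeomorphism that fixes $\sigma$ and is supported near a compact part of its interior. The distortion along $\sigma$ is now $1+O(\varepsilon)$. The supports for different cells of the same dimension can be taken disjoint, and there are at most $n$ stages.
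\end{proof}

\begin{lemma}\label{sequence}
Let $i_k\in\{1,\dots,d\}$ be congruent to $k$ modulo $d$. If $L$ is large, there are diffeomorphisms $\varphi_k$ of $V$, supported in $O$, such that the embeddings
\[
E_0:=\operatorname{id},\qquad E_k:=E_{k-1}\circ e_{i_k}\circ\varphi_k
\]
have uniformly bounded distortion and satisfy $|DE_k|\leq2^{-k}$ on $V$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the family of metrics pulled back by maps $u$ with distortion at most $2M_0^2$ and $|D^2u|\leq4M_0^2|Du|$. Let $\delta$ and $M$ be given by Lemma~\ref{nash}. For such $u$ and the corresponding $\varphi$, the map $E=u\circ\varphi$ has bounded distortion on $V$, and
\begin{equation}\label{inv}
E\text{ has distortion at most $2$ on }Y_\delta,\qquad|D^2E|\leq M_1|DE|\text{ on } V.
\end{equation}
Here $M_1$ depends only on $M_0$ and $M$. None of these constants depends on $L$.

Choose $L>\max\{C_1/\delta,\,M_0M_1,\,2M_0M\}$. Suppose that $E_{k-1}$ satisfies~\eqref{inv}, as $E_0$ does, and put $u=E_{k-1}\circ e_{i_k}$. Since $e_{i_k}(V)\subset Y_\delta$, the map $u$ has distortion at most $2M_0^2$. The chain rule gives
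\[
|Du|\geq\frac{|DE_{k-1}|}{2M_0L},\qquad
|D^2u|\leq|DE_{k-1}|\left(\frac{M_1M_0^2}{L^2}+\frac{M_0}{L}\right)\leq4M_0^2|Du|.
\]
So Lemma~\ref{nash} provides $\varphi_k$ such that $E_k$ again satisfies~\eqref{inv}. Moreover, $\sup|DE_k|\leq(M_0M/L)\sup|DE_{k-1}|$.
\end{proof}

We fix such an $L$. On $X=(\RR^4/G)\times\RR^d$ we use coordinates $(p,r,t)$, where $p\in P$ and $r$ is the distance from the axis. Put
\[
\varrho:=(mL^{d-1})^{-1/d},\qquad A_i(p,r,t):=(p,r/\varrho,\Lambda_it).
\]
Then $A_d\circ\dots\circ A_1$ is the dilation by $\varrho^{-d}$. Hence $A^{(k)}:=A_{i_k}\circ\dots\circ A_{i_1}$ is the dilation by $\varrho^{-k}$ composed with one of finitely many bilipschitz maps. This is the reason for letting the directions $t_i$ take turns.

Let $\beta(p,r,t)$, for $r$ close to $1$ and at most $1$, parametrize a thin product collar of $\partial V$ that misses $O$ and the sets $e_i(V)$, with $\beta(p,1,t)=(p,t)$. By~\eqref{ei} there are periodic homeomorphisms
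\[
\psi_i:\{\varrho\leq r\leq1\}\to V\setminus e_i(\intr V)
\]
that equal $\beta$ near $r=1$ and equal $e_i\circ\beta\circ A_i$ for $r=\varrho$. We extend $\psi_i$ by this last formula to $r$ slightly less than $\varrho$.

Fix $r_0<1$ close to $1$. By Sullivan's theorem~\cite{Sul,TV}, a homeomorphism between Lipschitz manifolds of dimension other than four can be approximated by locally bilipschitz ones, and the approximation can be made locally and relatively. We apply this modulo $\ZZ^d$. First we change $\beta$ near $r=r_0$ so that it is locally bilipschitz there. We change the $\psi_i$ accordingly near $r=r_0$ and $r=\varrho r_0$, so that
\begin{equation}\label{match}
\psi_i=\beta\ \text{ near } r=r_0,\qquad\psi_i=e_i\circ\beta\circ A_i\ \text{ near } r=\varrho r_0.
\end{equation}
Then we make each $\psi_i$ locally bilipschitz on the shell $\{\varrho r_0\leq r\leq r_0\}$, keeping~\eqref{match}. By periodicity the local bilipschitz constants are uniform.

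For $k\geq0$ define
\[
h:=E_k\circ\psi_{i_{k+1}}\circ A^{(k)}\quad\text{on }\{\varrho^{k+1}r_0\leq r\leq\varrho^kr_0\}.
\]
These definitions agree on the common boundaries, by~\eqref{match} and because $\varphi_{k+1}$ is the identity on the collar. If $V'$ is the part of $V$ enclosed by $\beta(\{r=r_0\})$, then $h$ maps the $k$-th shell onto $E_k(V')\setminus E_{k+1}(\intr V')$. So $h$ is an embedding of $\{0<r<r_0\}$. It is locally bilipschitz, and by Lemma~\ref{sequence} its distortion is bounded. After a reflection we may assume that it preserves orientation.

Let $f_0$ be the composition of the orbit map $\RR^n\to X$ with $h$. On the $k$-th shell we have $|Df_0|=O((2\varrho)^{-k})$, that is, $|Df_0|=O(r^{\alpha-1})$ for some $\alpha>0$. Hence $f_0$ extends continuously to the plane $\Pi=\{0\}\times\RR^d$. Off $\Pi$ it has bounded distortion and is $120$-to-one, so $|Df_0|^n$ is locally integrable across $\Pi$. Since $\HH^{n-1}(\Pi)=0$, it follows that $f_0$ is quasiregular on $\{r<r_0\}$. It is $G$-invariant, and $i(0,f_0)=120$.

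By~\cite{GMRV}, suitably normalized rescalings $z\mapsto c_j(f_0(\varepsilon_jz)-f_0(0))$, with $\varepsilon_j\to0$, converge to a quasiregular map $f:\RR^n\to\RR^n$ of degree $i(0,f_0)=120$. This map is $G$-invariant. An orbit outside $\Pi$ has $120$ points, so it is a whole fiber and $f$ has index one at each of its points. At a point of $\Pi$ the index is $120$ by invariance, so the point is a whole fiber. This completes the proof of Theorem~\ref{thm3}.

\section{Examples of branch sets}\label{examples}

We now deduce Theorem~\ref{thm1}. Let $f$ be a branched covering with $B_f\neq\emptyset$. If $\HH^{n-2}(B_f)>0$, the lower bound is clear. Otherwise Theorem~\ref{thm2} shows that $n\geq5$ and that $B_f$ contains a cohomology manifold of dimension $n-4$. Then $B_f$ has topological dimension at least $n-4$, and $\HH^{n-4}(B_f)>0$ by Szpilrajn's theorem. For quasiregular maps we also have $\dim B_f<n$ by~\cite{BH}.

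It remains to realize every $s\in[d(n),n)$. There is a quasiregular map $f:\RR^n\to\RR^n$ whose branch set is a plane $\Pi$ of dimension $d(n)$. For $n=3,4$ we take the winding map $(r,\theta,y)\mapsto(r,2\theta,y)$, and for $n\geq5$ the map of Theorem~\ref{thm3}.

Following Gehring and V\"ais\"al\"a~\cite{GV}, we place $2^n$ disjoint cubes in the interior of a cube centered on $\Pi$, in two ways. In the first arrangement the small cubes are centered on a line in $\Pi$. In the second their side length is $2^{-n/s}$ times that of the large cube. Iterating the two arrangements gives Cantor sets $A\subset\Pi$ and $A'$, with $\dim A'=s$. Iterating a bilipschitz map between the two arrangements gives a quasiconformal map $\phi$ of $\RR^n$ that takes $A$ to $A'$ and is locally bilipschitz outside $A$. The branch set of $f\circ\phi^{-1}$ is $\phi(\Pi)$, and
\[
\dim\phi(\Pi)=\max\{\dim A',\,d(n)\}=s.
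\]
This completes the proof of Theorem~\ref{thm1}.

\end{document}
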